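# Spin glasses on arbitrary graphs up to the Bethe threshold: correlation decay, sampling and counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an Ising model on an arbitrary graph, with arbitrary external fields and independent uniform coupling signs. We prove that the mean squared covariance of two spins is at most the sum of $\prod_e\tanh^2J_e$ over the self-avoiding walks joining them. This is the spin-glass analogue of Fisher's inequality, and it is an equality on trees at zero field. Hence the Edwards–Anderson model on $\mathbb Z^d$ is paramagnetic whenever $\kappa\,\mathbb E\tanh^2J<1$, where $\kappa$ is the connective constant. Under the corresponding condition, on every bounded-degree graph and on sparse Erdős–Rényi graphs, we prove that Glauber autocorrelations decay polynomially, that simulated annealing samples the Gibbs measure in total variation in polynomial time, and that a corrected belief propagation approximates the partition function in deterministic polynomial time.

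## 1. Introduction

Let $G=(V,E)$ be a finite simple graph with $n$ vertices, and let
$$\mu(\sigma)=\frac1Z\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big),\qquad \sigma\in\{\pm1\}^V .$$
Throughout, $J_e=\omega_eb_e$, where $b_e\ge0$ and the $\omega_e$ are independent uniform signs. Any independent symmetric couplings have this form after conditioning on their magnitudes. The fields $h_v$ are arbitrary but do not depend on the signs. The inverse temperature is absorbed into $J$.

Put $t_e=\tanh b_e$ and $b(v)=\sum_{e\ni v}b_e$. *Walk* always means self-avoiding walk, and $t(\gamma)=\prod_{e\in\gamma}t_e$.

For i.i.d. couplings on a tree with branching number $\kappa$, the zero-field spin-glass transition is at the *Bethe*, or Kesten–Stigum, threshold $\kappa\,\mathbb E\tanh^2J=1$ (see [BRZ, EKPS]). Can cycles and frustration produce order, or computational difficulty, at a higher temperature? The bounds of Fisher [F] and Weitz [W] ignore the signs and need $\kappa\,\mathbb E\tanh|J|<1$. This means couplings of order $1/\kappa$ rather than $1/\sqrt\kappa$. We reach the Bethe threshold with no assumption on the cycles of the graph.

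### 1.1 Best previous results

**Correlation decay.** Consider the Edwards–Anderson model on $\mathbb Z^d$, with $J=\beta X$ and $\mathbb EX^2=1$. Averaging over the signs at a vertex to obtain high-temperature estimates goes back to Fröhlich and Zegarlinski [FZ]. The best bound we know is due to Pei [P]: for $\pm1$ and Gaussian couplings, the spin-glass susceptibility is finite up to $\beta\approx0.741\,(2d)^{-1/2}$. Mean-field theory predicts a transition at $(1+o(1))(2d)^{-1/2}$. Bounds with the sharp tree constant on general graphs are known for a different disorder law, the planted (Nishimori) model [AB, PW].

**Sampling.** The spectral condition of [EKZ] applies to general graphs, but for couplings $\pm\beta$ and maximum degree $\Delta$ it requires at least $\beta<1/(2\sqrt\Delta)$. For the Viana–Bray model on $G(n,d/n)$, Liu, Mohanty, Rajaraman and Wu [LMRW] proved rapid mixing for $\beta\le(0.17-o_d(1))/\sqrt d$. They conjectured that the true threshold is $d\tanh^2\beta=1$. See [EZ] for Gaussian couplings. Sampling up to criticality was recently achieved for the Sherrington–Kirkpatrick model [DHMR]. Galanis and Zhang [GZ] sample colourings of $G(n,d/n)$, for large $d$, down to the asymptotic non-reconstruction threshold, and they discuss other symmetric models.

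**Counting.** For worst-case signs, approximating $Z$ is NP-hard once $(\Delta-1)\tanh\beta>1$ [SS]. For the antiferromagnet on a *random* regular graph, it is possible up to the Kesten–Stigum threshold [BHLLR, CWZ].

These recent sharp results concern mean-field models or random graphs. They do not cover lattices or general bounded-degree graphs.

### 1.2 New results

For $B\subseteq V$, let $W(x,B)=\sum_\gamma t(\gamma)^2$, summed over the walks from $x$ that meet $B$ exactly at their last vertex. Thus $W(x,B)=1$ if $x\in B$.

**Theorem 1 (Fisher's inequality for spin glasses).** For every graph, all magnitudes and all fields,
$$\mathbb E\,\mathrm{Cov}_\mu(\sigma_x,\sigma_y)^2\le W(x,\{y\}),\qquad \mathbb E\,\mathrm{Var}_\mu\big(\mu[\sigma_x\mid\sigma_B]\big)\le2\,W(x,B).$$

**Corollary 2 (Edwards–Anderson model).** Take i.i.d. symmetric couplings and deterministic fields on $\mathbb Z^d$. Suppose $\kappa_d\,\mathbb E\tanh^2J<1$, where $\kappa_d\le2d-1$ is the connective constant. Then there is a random Gibbs measure $\mu_J$ with the following properties.

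1. For each sequence of free, periodic or deterministic fixed boundary conditions, the Gibbs measures on $[-r,r]^d$ converge almost surely to $\mu_J$.
2. Almost surely $\mu_J$ is extremal. If $h=0$, then $\mu_J(\sigma_x)=0$ for all $x$.
3. $\mathbb E\,\mathrm{Cov}_{\mu_J}(\sigma_x,\sigma_y)^2\le C\lambda^{|x-y|_1}$ for some $C<\infty$ and $\lambda<1$.

The hypothesis holds whenever $\beta<(2d-1)^{-1/2}$. So the constant $0.741$ is replaced by the mean-field value $1$, in every dimension. For $\pm1$ couplings, the bounds $\kappa_2<2.68$ and $\kappa_3<4.74$ [PT] cover $\beta\le0.71$ on $\mathbb Z^2$ and $\beta\le0.49$ on $\mathbb Z^3$.

Now let $(\sigma(T))_{T\ge0}$ be the stationary heat-bath Glauber dynamics, with each site updated at rate one. Write $C_x(T)=\mathrm{Cov}(\sigma_x(0),\sigma_x(T))$. Define
$$\chi_\eta(x)=\sum_{\gamma\text{ from }x}t(\gamma)^2\prod_{v\in\gamma}e^{\eta(1+b(v))},$$
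where the sum includes the walk of length zero.

**Theorem 3 (relaxation).** For each $\eta\in(0,1]$ there is $a=a(\eta)>0$ such that, for every graph, all magnitudes, all fields and all $T>0$,
$$\mathbb E\,C_x(T)\le4\chi_\eta(x)\,T^{-a}.$$

For the algorithms we consider two classes of graphs.

* **(A)** $G$ is any graph of maximum degree at most $\Delta$ with at most $C_0\kappa^\ell$ walks of length $\ell$ from each vertex, for every $\ell$. For $\Delta\ge2$ one can always take $\kappa=\Delta-1$ and $C_0=2$.
* **(B)** $G\sim G(n,\kappa/n)$.

In both cases the fields are arbitrary and deterministic, and the couplings are i.i.d. and symmetric with
$$\kappa\,\mathbb E\tanh^2J<1,\qquad \mathbb Ee^{c|J|}<\infty\ \text{ for some }c>0. \tag{1}$$
Constants may depend on $\Delta,C_0,\kappa$ and the law of $J$, but not on $n$ or $h$. Lemma 8 shows that (1) makes $\mathbb E\chi_\eta(x)$ bounded for some $\eta>0$.

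Let $\mu_i$ be the Gibbs measure with couplings $(i/N)J$ and fields $h$. *Simulated annealing* draws a sample from the product measure $\mu_0$. Then, for $i=1,\dots,N$, it runs Glauber dynamics for $\mu_i$ for time $T$. It makes $nNT$ single-site updates in expectation.

**Theorem 4 (sampling).** Assume (A) or (B), and (1). There are $C,a>0$ such that the output law $\hat\mu$ of simulated annealing satisfies
$$\mathbb E\,\|\hat\mu-\mu\|_{\rm TV}\le C\big(nT^{-a/2}+n^2/N\big).$$
In particular, $\mathrm{poly}(n/\varepsilon)$ updates give total variation error at most $\varepsilon$, with probability at least $1-\varepsilon$ over the instance.

**Theorem 5 (counting).** Assume (A) or (B), and (1). There is a deterministic algorithm that computes $\log Z$ within $\pm\varepsilon$, with probability at least $1-\varepsilon$ over the instance. It uses $\mathrm{poly}(n/\varepsilon)$ arithmetic operations and evaluations of elementary functions.

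Section 7 shows that the threshold for correlation decay and relaxation cannot be improved over the class of all graphs. Theorem 4 gives a polynomial-time sampler throughout the range conjectured in [LMRW]. We do not prove their conjecture on mixing from a worst-case initial state. Corollary 2 makes no claim about boundary conditions chosen after seeing the couplings.

### 1.3 The idea

Montanari, Prabhakar and Tse [MPT] showed that belief propagation for a Gaussian model with random signs converges on the complete bipartite graph, despite its many short cycles. Its errors are sums over non-backtracking paths. After squaring and averaging over the signs, pairs of coinciding paths dominate, so convergence is governed by *squared* edge weights.

That argument uses linearity. We replace its cancellation identity $\mathbb E(\sum_j\omega_jc_j)^2=\sum_jc_j^2$ by Enflo's inequality [E], which holds for arbitrary Hilbert-valued functions of the signs. Flipping a pinned spin reverses all the signs around it. Enflo's inequality bounds the effect by the effects of single sign changes, and each of those costs at most a factor $t_e^2$.

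Treating the couplings of a pinned spin as random fields is a cavity step also used in [FZ, ABSY]. Here it can be iterated without loss. For the dynamics, the new ingredient is Lemma 6: the distance between two measures, as seen by slowly relaxing observables, is almost Hilbertian after a bounded change of time scale.

## 2. Proof of Theorem 1

### 2.1 A Hilbertian distance

For probability measures $P,P'$ on a finite set, put $\rho=(P-P')/2$ and $M=(P+P')/2$. Le Cam's divergence is
$$D(P,P')=\sum_\zeta\frac{\rho(\zeta)^2}{M(\zeta)}=\sup_F\frac{\rho(F)^2}{M(F^2)},$$
with $0/0=0$. It satisfies $\|P-P'\|_{\rm TV}^2\le D(P,P')\le1$. For $u,v\ge0$,
$$\frac{(u-v)^2}{2(u+v)}=\int_0^\infty\big(ue^{-us}-ve^{-vs}\big)^2\,ds .$$
Hence there is a map $\psi_0$ into a Hilbert space with
$$D(P,P')=\|\psi_0(P)-\psi_0(P')\|^2. \tag{2}$$

Let $k$ be uniform on $\{\pm1\}^{\mathcal N}$, and let $k^j$ be $k$ with coordinate $j$ flipped. Enflo's inequality states that, for every Hilbert-valued $\psi$,
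$$\mathbb E_k\|\psi(k)-\psi(-k)\|^2\le\sum_{j\in\mathcal N}\mathbb E_k\|\psi(k)-\psi(k^j)\|^2. \tag{3}$$
Indeed, in the Fourier–Walsh expansion the left side is $4\sum_{|S|\text{ odd}}\|\hat\psi(S)\|^2$ and the right side is $4\sum_S|S|\,\|\hat\psi(S)\|^2$.

### 2.2 Removing a vertex

Fix $x$, with neighbour set $\mathcal N$. Let $Q^x_\pm$ be the law of $\sigma_{V\setminus x}$ under $\mu$ given $\sigma_x=\pm1$.

For $k\in\{\pm1\}^{\mathcal N}$, let $h^k$ be obtained from $h$ by adding $k_jb_{xj}$ at each $j\in\mathcal N$. Let $P_k$ be the Gibbs measure on $G-x$ with fields $h^k$. Then
$$Q^x_+=P_k,\qquad Q^x_-=P_{-k}\qquad\text{for }k=(\omega_{xj})_{j\in\mathcal N}. \tag{4}$$
The family $(P_k)_k$ depends only on the signs in $G-x$, which are independent of the signs at $x$.

The measures $P_k$ and $P_{k^j}$ differ only in the field at $j$. So they have the same conditional laws given $\sigma_j$. Let $p$ and $p'$ be their probabilities of $\{\sigma_j=1\}$. The two odds differ by a factor $e^{2b_{xj}}$. Thus both $p/p'$ and $(1-p)/(1-p')$ lie in $[e^{-2b_{xj}},e^{2b_{xj}}]$. This gives $|p-p'|\le t_{xj}(p+p')$ and $|p-p'|\le t_{xj}(2-p-p')$. Consequently
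$$(p-p')^2\le t_{xj}^2\,w,\qquad w:=\min(p+p',\,2-p-p')\le1. \tag{5}$$

### 2.3 The induction

A superscript $B$ denotes the marginal on $B$. We show by induction on $|V|$ that, for all fields and all $x\notin B$,
$$\mathbb E\,D\big((Q^x_+)^B,(Q^x_-)^B\big)\le W(x,B). \tag{6}$$
By (2), (3) and (4), the left side is at most $\sum_{j\in\mathcal N}\mathbb E\,D(P_k^B,P_{k^j}^B)$. In particular it vanishes if $x$ is isolated.

Let $U_\pm$ be the law of $\sigma_B$ under $P_k$ given $\sigma_j=\pm1$. Then
$$P_k^B-P_{k^j}^B=(p-p')(U_+-U_-),\qquad P_k^B+P_{k^j}^B\ge w\,(U_++U_-).$$
By (5), $D(P_k^B,P_{k^j}^B)\le t_{xj}^2D(U_+,U_-)$.

Now fix $k$ and average over the signs in $G-x$. The fields $h^k$ do not depend on these signs. Therefore $\mathbb ED(U_+,U_-)\le W_{G-x}(j,B)$, by induction if $j\notin B$ and by $D\le1$ if $j\in B$. Since $W(x,B)=\sum_jt_{xj}^2W_{G-x}(j,B)$, this proves (6).

To deduce the theorem, now let $p=\mu(\sigma_x=1)$, $q=1-p$ and $w=2\min(p,q)$. Take $\rho$ and $M$ for the pair in (6), and let $D$ be its divergence. For $F=F(\sigma_B)$ we have $\mathrm{Cov}_\mu(\sigma_x,F)=4pq\,\rho(F)$. Taking $B=\{y\}$ and $F=\sigma_y$ gives the first claim.

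For the second, $\mu(F^2)\ge wM(F^2)$ and $(4pq)^2\le4pq\le2w$. So
$$\mathrm{Var}_\mu(\mu[\sigma_x\mid\sigma_B])=\sup_{F=F(\sigma_B)}\frac{\mathrm{Cov}_\mu(\sigma_x,F)^2}{\mu(F^2)}\le2D .$$
The cases $x=y$ and $x\in B$ are trivial. ∎

## 3. Proof of Corollary 2

Let $A$ and $B$ be disjoint vertex sets in a finite graph. Let $h,h'$ be fields that agree off $A$ and do not depend on the signs. Then
$$\mathbb E\,\|\mu_h^B-\mu_{h'}^B\|_{\rm TV}\le\sum_{x\in A}W(x,B)^{1/2}. \tag{7}$$
To see this, change the field at one vertex $x\in A$ at a time. The marginals before and after the change are mixtures of the same two measures $(Q_\pm^x)^B$. Their distance is therefore at most $D((Q_+^x)^B,(Q_-^x)^B)^{1/2}$, and (6) applies. By taking limits, (7) also holds for infinite fields on $A$, that is, for pinned spins.

Choose $\kappa>\kappa_d$ with $\lambda:=\kappa\,\mathbb E\tanh^2J<1$. There are at most $C\kappa^\ell$ walks of length $\ell$ from a vertex of $\mathbb Z^d$. The same holds on a torus, by lifting. The edges of a walk are distinct, so averaging over the magnitudes gives
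$$\mathbb EW(x,B)\le C\lambda^{\mathrm{dist}(x,B)}.$$

Let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. Let $\mu_r$ be the Gibbs measure on $\Lambda_r$ with any of the allowed boundary conditions, and let $\mu_r^+$ be the one with plus boundary conditions. A fixed boundary condition acts as a field independent of the couplings inside $\Lambda_r$. Pinning $\Lambda_r\setminus\Lambda_{r-1}$ to $+1$ turns $\mu_r$ into $\mu^+_{r-1}$. So for $B\subseteq\Lambda_m$ and $r>m$, (7) and Jensen's inequality give
$$\mathbb E\,\|\mu_r^B-(\mu^+_{r-1})^B\|_{\rm TV}\le Cr^{d-1}\lambda^{(r-m)/2}.$$
This is summable in $r$. Taking $\mu_r=\mu_r^+$ shows that $\mu_r^+$ converges almost surely to a Gibbs measure $\mu_J$. The same bound shows that every allowed sequence has this limit.

Part 3 now follows from Theorem 1 and bounded convergence. If $h=0$, the free measures are invariant under the global spin flip, and so is $\mu_J$.

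It remains to prove extremality. Sum (7) over all pairs of pinnings of a finite set $A$, and pass to the limit. For every finite $B$ disjoint from $A$ we obtain
$$\mathbb E\,\|\mu_J^{A\cup B}-\mu_J^A\otimes\mu_J^B\|_{\rm TV}\le C\,4^{|A|}|A|\,\lambda^{\mathrm{dist}(A,B)/2}.$$
The distance on the left increases with $B$. Let $B\uparrow\mathbb Z^d\setminus\Lambda_r$, and then let $r\to\infty$. It follows that, almost surely, the tail $\sigma$-field is independent of every local event under $\mu_J$. So it is trivial, and tail triviality of a Gibbs measure is equivalent to extremality [G, Theorem 7.7]. ∎

## 4. Proof of Theorem 3

For a positive probability measure $P$ on $\{\pm1\}^U$, let $-\mathcal L_P$ be the heat-bath generator. Its Dirichlet form is
$$\mathcal E_P(F)=\langle F,\mathcal L_PF\rangle_P=\sum_{\{\sigma,\sigma'\}}\frac{P(\sigma)P(\sigma')}{P(\sigma)+P(\sigma')}\big(F(\sigma)-F(\sigma')\big)^2,$$
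summed over the edges of the hypercube. Put
$$\|F\|_{P,\tau}^2=P(F^2)+\tau\mathcal E_P(F).$$
The function $uv/(u+v)$ is increasing in each variable and homogeneous of degree one. Hence $P\le AP'$ implies $\mathcal E_P\le A\mathcal E_{P'}$ and $\|F\|^2_{P,\tau}\le A\|F\|^2_{P',\tau}$.

With $\rho=(P-P')/2$ and $M=(P+P')/2$ as before, define
$$D_\tau(P,P')=\sup_F\frac{\rho(F)^2}{\|F\|^2_{M,\tau}} .$$
This measures how well $P$ and $P'$ are distinguished by observables that vary slowly on the time scale $\tau$.

### 4.1 An approximate Hilbert embedding

**Lemma 6.** Let $\nu$ be a positive probability measure on $\{\pm1\}^U$. Let $A\ge1$, $\delta\in(0,1]$ and $\tau>0$. There is a Hilbert-valued map $\psi$ such that, for all probability measures $P,P'$ lying between $\nu/A$ and $A\nu$,
$$\frac{1}{1+\delta}\,D_{5A^4\tau/\delta^2}(P,P')\ \le\ \|\psi(P)-\psi(P')\|^2\ \le\ (1+2\delta)\,D_\tau(P,P').$$

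*Proof.* Put $s=A^2\tau/\delta\ge\tau$ and
$$K=(1+s\mathcal L_\nu)^{-1}=\int_0^\infty e^{-u}e^{-us\mathcal L_\nu}\,du .$$
This is a Markov kernel, and it is self-adjoint and positive on $L^2(\nu)$. Define
$$\psi(P)=\psi_0(PK)\ \oplus\ \sqrt{\delta/A}\;K^{1/2}\Big(\frac{P}{2\nu}\Big),$$
with the second component in $L^2(\nu)$. Writing $g=\rho/\nu$, we have
$$\|\psi(P)-\psi(P')\|^2=D(PK,P'K)+\frac\delta A\langle g,Kg\rangle_\nu. \tag{8}$$

*Upper bound.* The spectral theorem gives $s\mathcal E_\nu(KF)\le\nu(F^2)$. Also $\nu=\nu K\le A\,MK$. By Jensen's inequality,
$$\|KF\|_{M,\tau}^2\le(MK)(F^2)+\frac{\tau A}{s}\nu(F^2)\le(1+\delta)(MK)(F^2).$$
Since $(\rho K)(F)=\rho(KF)$, it follows that $D(PK,P'K)\le(1+\delta)D_\tau(P,P')$.

Next, $\|F\|_{M,\tau}^2\le A\|F\|^2_{\nu,s}$, so
$$\langle g,Kg\rangle_\nu=\sup_F\frac{\rho(F)^2}{\|F\|_{\nu,s}^2}\le A\,D_\tau(P,P').$$
Substituting both estimates into (8) gives the upper bound.

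*Lower bound.* Split
$$\rho(F)=(\rho K)(F)+\langle g,(1-K)F\rangle_\nu .$$
As operators, $1-K=s\mathcal L_\nu K$ and $s^2\mathcal L_\nu^2K\le s\mathcal L_\nu$. Therefore
$$|\rho(F)|\le D(PK,P'K)^{1/2}\,\big((MK)(F^2)\big)^{1/2}+\langle g,Kg\rangle_\nu^{1/2}\,\big(s\mathcal E_\nu(F)\big)^{1/2}. \tag{9}$$

Let $X\sim M$ and $Y\sim K(X,\cdot)$. Since $M\le A\nu$, the mean of $(F(Y)-F(X))^2$ is at most $2A\langle F,(1-K)F\rangle_\nu\le2As\,\mathcal E_\nu(F)$. We use the elementary inequality
$$(u+v)^2\le(1+\delta)u^2+(2/\delta)v^2. \tag{10}$$
It gives
$$(MK)(F^2)\le(1+\delta)M(F^2)+\frac{4As}{\delta}\mathcal E_\nu(F).$$
Now apply Cauchy–Schwarz to (9), using (8):
$$\rho(F)^2\le\|\psi(P)-\psi(P')\|^2\Big[(1+\delta)M(F^2)+\frac{5As}{\delta}\mathcal E_\nu(F)\Big].$$
Finally, $\mathcal E_\nu\le A\mathcal E_M$ and $5A^2s/\delta=5A^4\tau/\delta^2$. ∎

### 4.2 Removing one spin from an observable

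**Lemma 7.** Let $M$ be a positive probability measure on $\{\pm1\}^U$, and let $j\in U$. Put $p=M(\sigma_j=1)$, $q=1-p$ and $w=2\min(p,q)$. Let $Q_\pm$ be the laws of the other spins given $\sigma_j=\pm1$, and suppose $\Gamma^{-1}\le Q_+/Q_-\le\Gamma$. For a function $F$, let $F_\pm$ be its restrictions to $\sigma_j=\pm1$, and put
$$I(F)=\tfrac12\big(Q_+(F_+)-Q_-(F_-)\big).$$
Then, for all $\delta\in(0,1]$ and $\tau>0$,
$$w\,I(F)^2\le(1+\delta)\big[D_\tau(Q_+,Q_-)+\min(1,1/\tau)\big]\,\|F\|^2_{M,\,5\Gamma\tau/\delta}.$$

*Proof.* Let $m=\frac12(Q_+(F_+^2)+Q_-(F_-^2))$. Then $wm\le M(F^2)$ and $I(F)^2\le m$. This settles the case $\tau\le1$.

Let $\tau>1$, and assume by symmetry that $p\ge\frac12$. Put $u=F_+-F_-$ and $\bar Q=(Q_++Q_-)/2$. Then
$$I(F)=\tfrac12(Q_+-Q_-)(F_+)+\tfrac12Q_-(u).$$
By Cauchy–Schwarz,
$$I(F)^2\le\Big[D_\tau(Q_+,Q_-)+\frac1\tau\Big]\Big[\bar Q(F_+^2)+\tau\mathcal E_{\bar Q}(F_+)+\frac\tau4Q_-(u^2)\Big]. \tag{11}$$
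By (10), $\bar Q(F_+^2)\le(1+\delta)m+\delta^{-1}Q_-(u^2)$. Also $\mathcal E_{\bar Q}\le\Gamma\mathcal E_{Q_+}$. So the second bracket in (11) is at most
$$(1+\delta)m+\tau\Gamma\,\mathcal E_{Q_+}(F_+)+\frac{5\tau}{4\delta}Q_-(u^2). \tag{12}$$

In $\mathcal E_M(F)$, keep only the hypercube edges inside $\{\sigma_j=1\}$ and those in direction $j$. This gives
$$\mathcal E_M(F)\ge p\,\mathcal E_{Q_+}(F_+)+\sum_\zeta\frac{pq\,Q_+(\zeta)Q_-(\zeta)}{pQ_+(\zeta)+qQ_-(\zeta)}u(\zeta)^2\ge\frac w2\mathcal E_{Q_+}(F_+)+\frac{w}{4\Gamma}Q_-(u^2).$$
Hence $w$ times (12) is at most $(1+\delta)M(F^2)+(5\Gamma\tau/\delta)\mathcal E_M(F)$. ∎

### 4.3 The recursion

Set
$$\delta=\frac\eta8,\qquad a=\frac{\eta}{2\log(25\delta^{-3})}.$$
Then $12a\le\eta$, $5^a\le e^\eta$, and
$$(1+\delta)^2(1+2\delta)(25\delta^{-3})^a\le e^\eta. \tag{13}$$
For an induced subgraph $H\subseteq G$ and $x\in H$, define
$$\Psi(H,x)=\sup_{h,\ \tau>0}\ \tau^a\,\mathbb E\big[D_\tau(Q^x_+,Q^x_-)+\min(1,1/\tau)\big],$$
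where $Q_\pm^x$ refers to the model on $H$ with fields $h$. We always compute $b(v)$ in $G$, which bounds its value in $H$.

Use the notation of Section 2.2 in $H$. Let $\nu$ be the Gibbs measure on $H-x$ with fields $h$. It does not depend on $k$, and every $P_k$ lies between $\nu/A$ and $A\nu$ for $A=e^{2b(x)}$. Fix the signs in $H-x$, and put $\tau'=\tau\delta^2/(5A^4)$. Lemma 6, applied at scale $\tau'$, and (3) give
$$\mathbb E_kD_\tau(P_k,P_{-k})\le(1+\delta)(1+2\delta)\sum_{j\in\mathcal N}\mathbb E_kD_{\tau'}(P_k,P_{k^j}). \tag{14}$$

Let $Q^{k,j}_\pm$ be the common conditional laws of the remaining spins under $P_k$ and $P_{k^j}$, given $\sigma_j=\pm1$. Their ratio lies between $\Gamma^{-1}$ and $\Gamma$ for $\Gamma=e^{4b(j)}$. Apply Lemma 7 to $M=(P_k+P_{k^j})/2$. Its parameter $w$ is the one in (5). With $p,p'$ as in (5), we have $\frac12(P_k-P_{k^j})(F)=(p-p')I(F)$, whose square is at most $t_{xj}^2wI(F)^2$. Hence
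$$D_{\tau'}(P_k,P_{k^j})\le(1+\delta)\,t_{xj}^2\big[D_{\tau_j}(Q_+^{k,j},Q_-^{k,j})+\min(1,1/\tau_j)\big], \tag{15}$$
where
$$\tau_j=\frac{\tau'\delta}{5\Gamma}=\frac{\tau\,\delta^3}{25\,e^{8b(x)+4b(j)}}.$$

For fixed $k$, the mean of the bracket in (15) over the signs in $H-x$ is at most $\tau_j^{-a}\Psi(H-x,j)$. Combining (4) and (13)–(15) with $\tau^a\min(1,1/\tau)\le1$, we obtain
$$\Psi(H,x)\le1+\sum_{j\in\mathcal N}t_{xj}^2\,e^{\eta+8ab(x)+4ab(j)}\,\Psi(H-x,j).$$
Each step deletes a vertex, so the iteration terminates. It gives
$$e^{4ab(x)}\Psi(G,x)\le\sum_{\gamma\text{ from }x}t(\gamma)^2e^{\eta|\gamma|}\prod_{v\in\gamma}e^{12ab(v)}\le e^{-\eta}\chi_\eta(x), \tag{16}$$
where $|\gamma|$ is the number of edges of $\gamma$.

For an observable $f$, put $\bar f=f-\mu(f)$ and
$$R_T^\mu(f)=\langle\bar f,(1+T\mathcal L_\mu)^{-1}\bar f\rangle_\mu=\sup_F\frac{\mathrm{Cov}_\mu(f,F)^2}{\|F\|_{\mu,T}^2}.$$
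Apply Lemma 7 to $M=\mu$ at the vertex $x$, with its parameter $\delta$ equal to $1$, with $\Gamma=e^{4b(x)}$, and with $\tau=T/(5\Gamma)$. We have $\mathrm{Cov}_\mu(\sigma_x,F)=4pq\,I(F)$ and $(4pq)^2\le2w$. Together with (16), this yields
$$\mathbb E\,R_T^\mu(\sigma_x)\le4(5\Gamma/T)^a\,\Psi(G,x)\le4\chi_\eta(x)T^{-a}. \tag{17}$$
Since $e^{-2u}\le e^{-u}\le(1+u)^{-1}$ for $u\ge0$,
$$\|e^{-T\mathcal L_\mu}\bar f\|_{L^2(\mu)}^2\le\langle\bar f,e^{-T\mathcal L_\mu}\bar f\rangle_\mu\le R_T^\mu(f). \tag{18}$$
For $f=\sigma_x$ the middle term is $C_x(T)$. This proves Theorem 3. ∎

## 5. Proof of Theorem 4

**Lemma 8.** Assume (A) or (B), and (1). There are $\eta\in(0,1]$ and $C<\infty$ with $\mathbb E\chi_\eta(x)\le C$ for all $n$ and $x$.

*Proof.* Put $m_\eta=\mathbb Ee^{2\eta|J|}$ and $u_\eta=\mathbb E[e^{2\eta|J|}\tanh^2J]$. For a walk $\gamma$, the sum $\sum_{v\in\gamma}b(v)$ is at most twice the sum of $|J_e|$ over the edges touching $\gamma$.

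In case (A), a walk of length $\ell$ touches at most $\Delta(\ell+1)$ edges. So the walks of length $\ell$ contribute at most
$$C_0(\kappa u_\eta)^\ell(e^\eta m_\eta^\Delta)^{\ell+1}.$$

In case (B), there are at most $n^\ell$ candidate walks, each present with probability $(\kappa/n)^\ell$. At most $n(\ell+1)$ other pairs of vertices touch a given walk. Each contributes an independent factor of mean at most $1+\frac\kappa n(m_\eta-1)$. So the total contribution is at most
$$(\kappa u_\eta)^\ell\, e^{(\eta+\kappa(m_\eta-1))(\ell+1)}.$$

As $\eta\downarrow0$, we have $m_\eta\to1$ and $\kappa u_\eta\to\kappa\,\mathbb E\tanh^2J<1$. Both series therefore converge for small $\eta$. ∎

Fix this $\eta$ and $a=a(\eta)$. Until the last paragraph of the proof, we condition on the graph and the magnitudes.

**Edge observables.** Let $xy\in E$. For $s=\pm1$, put $p_s=\mu(\sigma_x=s)$, $Q_s=Q^x_s$ and $m_s=Q_s(\sigma_y)$. Then
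$$\sigma_x\sigma_y=\sigma_x(\sigma_y-m_{\sigma_x})+\frac{m_++m_-}{2}\,\sigma_x+\text{constant},$$
and so
$$\mathrm{Cov}_\mu(\sigma_x\sigma_y,F)=\sum_ss\,p_s\,\mathrm{Cov}_{Q_s}(\sigma_y,F_s)+\frac{m_++m_-}2\,\mathrm{Cov}_\mu(\sigma_x,F).$$
We have $\sum_sp_s\|F_s\|^2_{Q_s,T}\le\|F\|^2_{\mu,T}$. By Cauchy–Schwarz,
$$R_T^\mu(\sigma_x\sigma_y)\le2\big(R_T^{Q_+}(\sigma_y)+R_T^{Q_-}(\sigma_y)+R_T^\mu(\sigma_x)\big).$$
Given the signs at $x$, each $Q_s$ is a Gibbs measure on $G-x$ whose fields do not depend on the remaining signs. Moreover $\chi_\eta(y)$ cannot increase when $x$ is deleted. Hence (17) gives
$$\mathbb E\,R_T^\mu(\sigma_x\sigma_y)\le16\big(\chi_\eta(x)+\chi_\eta(y)\big)T^{-a}. \tag{19}$$
Since $\chi_\eta$ is increasing in the magnitudes, (19) also holds with any $\mu_i$ in place of $\mu$.

**One stage of annealing.** Let $\mathcal H(\sigma)=\sum_{xy\in E}J_{xy}\sigma_x\sigma_y$ and $\bar{\mathcal H}=\mathcal H-\mu_i(\mathcal H)$. Let $S=\sum_xb(x)$, so that $|\bar{\mathcal H}|\le S$. Suppose first that $S\le N$. The density of $\mu_{i-1}$ with respect to $\mu_i$ is
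$$r=e^{-\bar{\mathcal H}/N}/z,\qquad z=\mu_i(e^{-\bar{\mathcal H}/N}).$$
For $|u|\le1$ we have $0\le e^{-u}-1+u\le u^2$. Hence
$$\|r-e^{-\bar{\mathcal H}/N}\|_{L^1(\mu_i)}=z-1\le S^2/N^2,\qquad \|r-1+\bar{\mathcal H}/N\|_{L^1(\mu_i)}\le2S^2/N^2 .$$

Let $K_i=e^{-T\mathcal L_{\mu_i}}$. By reversibility, $\mu_{i-1}K_i$ has density $K_ir$ with respect to $\mu_i$. Also $K_i$ is a contraction on $L^1(\mu_i)$. By (18),
$$\|\mu_{i-1}K_i-\mu_i\|_{\rm TV}\le\frac1{2N}\sum_{xy\in E}b_{xy}\,R_T^{\mu_i}(\sigma_x\sigma_y)^{1/2}+\frac{S^2}{N^2}.$$

**All stages.** Markov kernels contract total variation, so the errors of the $N$ stages add. Averaging over the signs and using (19), we get
$$\mathbb E\|\hat\mu-\mu\|_{\rm TV}\le2T^{-a/2}\sum_xb(x)\chi_\eta(x)^{1/2}+\frac{S^2}{N}. \tag{20}$$
If $S>N$, then (20) holds trivially.

Finally, the walk of length zero gives $b(x)^2\le2\eta^{-2}\chi_\eta(x)$. Also $S^2\le n\sum_xb(x)^2$. Average (20) over the graph and the magnitudes, and apply Lemma 8. This proves the bound in Theorem 4. The last statement of the theorem follows from Markov's inequality. ∎

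## 6. Proof of Theorem 5

For the model on an induced subgraph $H$ with fields $h$, let
$$\theta(H,h,x)=\tfrac12\log\frac{\mu(\sigma_x=1)}{\mu(\sigma_x=-1)}.$$

**An exact recursion.** Use the notation of Section 2.2. Let $\omega=(\omega_{xj})_{j\in\mathcal N}$, and let $f(k)$ be the logarithm of the partition function of $P_k$. Then
$$\theta(H,h,x)=h_x+\tfrac12\big(f(\omega)-f(-\omega)\big).$$
Let $\partial_jf=\frac12(f|_{k_j=1}-f|_{k_j=-1})$, a function of $(k_i)_{i\ne j}$. Let $h^{k,j}$ be $h^k$ with the term $k_jb_{xj}$ omitted. Since $e^{\pm b\sigma_j}=(1\pm\sigma_j\tanh b)\cosh b$,
$$\partial_jf(k)=\phi_j\big(\theta(H-x,h^{k,j},j)\big),\qquad\phi_j(u):=\operatorname{artanh}(t_{xj}\tanh u). \tag{21}$$
Note that $|\phi_j|\le b_{xj}$ and $|\phi_j'|\le t_{xj}$.

For arbitrary functions $g_j:\{\pm1\}^{\mathcal N\setminus j}\to\mathbb R$, define
$$(\Pi g)(k)=\sum_{S\subseteq\mathcal N,\ |S|\text{ odd}}\Big(\frac1{|S|}\sum_{j\in S}\hat g_j(S\setminus j)\Big)\prod_{i\in S}k_i .$$
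For $j\in S$ we have $\widehat{\partial_jf}(S\setminus j)=\hat f(S)$. So $\Pi(\partial f)$ is the odd part of $f$, and
$$\theta(H,h,x)=h_x+\Pi(\partial f)(\omega). \tag{22}$$
The map $\Pi$ is linear. By Parseval's identity and Jensen's inequality,
$$\mathbb E_k(\Pi g)^2\le\sum_j\mathbb E_k\,g_j^2. \tag{23}$$

**The algorithm.** Put $\theta_0=0$. For $\ell\ge1$, define
$$\theta_\ell(H,h,x)=h_x+(\Pi g)(\omega),\qquad g_j(k)=\phi_j\big(\theta_{\ell-1}(H-x,h^{k,j},j)\big).$$
On a tree each $g_j$ is constant, so $(\Pi g)(\omega)=\sum_j\omega_jg_j$. This is the usual belief propagation update. In general, the higher Fourier terms correct for cycles.

**The error.** Let $e_\ell(H,x)=\sup_h\mathbb E(\theta_\ell-\theta)^2$, where the mean is over the signs in $H$. By (21)–(23),
$$e_1(H,x)\le\sum_jb_{xj}^2,\qquad e_\ell(H,x)\le\sum_jt_{xj}^2\,e_{\ell-1}(H-x,j)\quad(\ell\ge2).$$
Here we again used that, for fixed $k$, the fields $h^{k,j}$ do not depend on the signs in $H-x$.

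Thus $e_\ell(H,x)$ is at most a sum over the walks of length $\ell$ from $x$, with weight $b_e^2$ on the last edge and $t_e^2$ on the others. In cases (A) and (B), its mean is at most $C\lambda^{\ell-1}$, where $\lambda=\kappa\,\mathbb E\tanh^2J<1$.

Order the vertices as $x_1,\dots,x_n$. Let $H_i=G-\{x_1,\dots,x_{i-1}\}$, and let $h^{(i)}$ be the fields on $H_i$ obtained by pinning the deleted spins to $+1$. These fields are independent of the signs in $H_i$. The chain rule for the probability of the all-plus configuration gives
$$\log Z=\sum_eJ_e+\sum_vh_v+\sum_{i=1}^n\log\big(1+e^{-2\theta(H_i,h^{(i)},x_i)}\big).$$
The algorithm outputs this expression with $\theta_\ell$ in place of $\theta$.

The function $\log(1+e^{-2u})$ is $2$-Lipschitz, so the mean squared error of the output is at most $4Cn^2\lambda^{\ell-1}$. For some $\ell=O(\log(2n/\varepsilon))$ this is at most $\varepsilon^3/2$. The error then exceeds $\varepsilon$ with probability at most $\varepsilon/2$.

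**The cost.** A call at a vertex of degree $d$ makes $2^{d-1}$ recursive calls per neighbour and $O(n8^d)$ other operations. So one evaluation of $\theta_\ell$ at $x$ costs at most
$$O(n)\sum_{\gamma\text{ from }x,\ |\gamma|<\ell}\ \prod_{v\in\gamma}8^{\deg v}.$$
In case (A) this is at most $nC^\ell$.

In case (B), count the edges touching $\gamma$ as in Lemma 8. The walks of length $r$ contribute at most $(64\kappa)^re^{63\kappa(r+1)}$ to the mean of the sum. So the expected cost is again at most $nC^\ell$.

Stop the algorithm if its total cost exceeds $2/\varepsilon$ times the resulting bound on its mean. This happens with probability at most $\varepsilon/2$, and the running time is $\mathrm{poly}(n/\varepsilon)$. ∎

## 7. Sharpness

The following computation on trees is standard; compare [EKPS, BKMP]. Take the $\kappa$-ary tree of depth $r$ with root $o$, zero field, and $t_e=t$ for all edges.

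Here $\mathrm{Cov}(\sigma_x,\sigma_y)^2=t^{2\,\mathrm{dist}(x,y)}$. So the first inequality of Theorem 1 is an equality. If $\kappa t^2\ge1$, the susceptibility $\sum_y\mathrm{Cov}(\sigma_o,\sigma_y)^2$ diverges as $r\to\infty$.

Now suppose $\kappa t^2>1$. Let $F=\sum_ys_y\sigma_y$, summed over the leaves, where $s_y$ is the product of the signs from $o$ to $y$. Then
$$\mathrm{Cov}(\sigma_o,F)=(\kappa t)^r,\qquad \mu(F^2)\le\kappa^r\sum_{i=0}^r(\kappa t^2)^i\le C(\kappa t)^{2r},\qquad\mathcal E_\mu(F)\le\kappa^r .$$
Hence $\liminf_{r\to\infty}R_T^\mu(\sigma_o)\ge1/C$ for every $T$. But
$$R^\mu_T(\sigma_o)=\int_0^\infty e^{-u}C_o(uT)\,du .$$
So beyond the Bethe threshold, the autocorrelation does not tend to zero uniformly in the size of the graph.
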